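# Operator norms over finite fields, nonlinear Roth theorems, and the Bourgain–Chang conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Bourgain and Chang on the bilinear operator attached to the progression $x,x+y,x+y^2$. For almost all primes $p$ we also construct subsets of $\mathbb F_p$ of size $p^{1/2+c}$ without such progressions. In the positive direction, we prove that the operator norm of any matrix of exponential sums over $\mathbb F_q$ is governed by an integer power of $\sqrt q$. Any asymptotic cancellation therefore improves itself to a saving of $q^{-1/2}$. This gives the optimal exponent $1/4$ for all three-point progressions and corners defined by independent rational functions, the optimal exponent $1/2$ in Tao's algebraic regularity lemma, and an Elekes–Rónyai theorem valid down to the subfield barrier.

## 1. Results

Throughout, $k=\mathbb F_q$ has characteristic $p$, and $\psi$ is a nontrivial additive character of $k$. We write $\mathbb E$ for an average and $\|f\|_2=(\mathbb E|f|^2)^{1/2}$. For a matrix, $\|\cdot\|$ is the usual operator norm. The notation $X\lesssim Y$ means $X=O(Y)$.

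### 1.1 The Bourgain–Chang conjecture

Let $\mathcal N_p$ be the least constant such that, for all $f,g:\mathbb F_p\to\mathbb C$,
$$\big\|\mathbb E_y f(x+y)g(x+y^2)-\mathbb Ef\,\mathbb Eg\big\|_2\le \mathcal N_p\|f\|_2\|g\|_2 .$$
By Parseval's identity, this is the norm of the bilinear operator studied by Kavrut and Wu [KW]. Bourgain and Chang [BC] conjectured that $\mathcal N_p\lesssim_\varepsilon p^{-1/2+\varepsilon}$; see [KW, Conjecture 1.1].

A bound $\mathcal N_p\lesssim p^{-\delta}$ implies that every set of size $Cp^{1-2\delta/3}$ contains a progression $x,x+y,x+y^2$ with $y\ne0$. Such bounds were proved with $\delta=1/10$ in [BC], $1/8$ by Dong, Li and Sawin [DLS], $3/16$ in [KW], and $1/4$ by Lewko [Le]. For progression-free sets in prime fields, the best known exponent was the greedy one, $1/2$. Lewko obtained $2/3$ when $q$ is a cube.

**Theorem A.** *There is an absolute constant $c>0$ with the following properties.*

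1. *For every sufficiently large prime $p$, we have $\mathcal N_p\ge p^{-1/2+c}$. Thus the Bourgain–Chang conjecture is false.*
2. *For all but $O(N^{1-c})$ primes $p\le N$, some $A\subset\mathbb F_p$ with $|A|\ge p^{1/2+c}$ contains no $x,x+y,x+y^2$ with $y\neq0$.*

### 1.2 General progressions and corners

The arguments of [KW] and [Le] use the evaluation of Gauss sums, and do not extend to general pairs of polynomials. The previous results for general pairs were as follows.

- For progressions $x,x+P(y),x+Q(y)$ with linearly independent polynomials, Peluse [Pe] showed that density $Cp^{-1/24}$ suffices. This was improved to $Cp^{-1/12}$ in [DLS].
- For polynomial corners in $\mathbb F_p^2$, Han, Lacey and Yang [HLY] obtained density $Cp^{-1/16}$ under a restriction on the degrees. Li, Shen, Truong and Wu [LSTW] obtained $Cp^{-1/14}$ in general.
- For general rational functions, small power savings are due to Hong and Lim [HL] for progressions and to Lim [Li] for corners.

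We obtain density $Cq^{-1/6}$ in all these problems.

For $f:k^2\to\mathbb C$, let $\mathbb E_1f$ and $\mathbb E_2f$ be its averages in $x_1$ and $x_2$. Put
$$\|f\|_{\rm row}^4=\mathbb E_{x_2}\big(\mathbb E_{x_1}|f|^2\big)^2,\qquad \|f\|_{\rm col}^4=\mathbb E_{x_1}\big(\mathbb E_{x_2}|f|^2\big)^2 .$$
Below, $\mathbb E_y$ means $q^{-1}\sum_y$ with poles omitted.

**Theorem B.** *Let $P,Q\in k(y)$ have degree at most $d$, with $1,P,Q$ linearly independent, and let $p\ge p_0(d)$. Then*
$$\big\|\mathbb E_y f(x_1+P(y),x_2)\,g(x_1,x_2+Q(y))-\mathbb E_1f\,\mathbb E_2g\big\|_2\lesssim_d q^{-1/4}\|f\|_{\rm row}\|g\|_{\rm col}.\tag{1}$$
*In particular, for functions of one variable,*
$$\big\|\mathbb E_y f(x+P(y))\,g(x+Q(y))-\mathbb Ef\,\mathbb Eg\big\|_2\lesssim_d q^{-1/4}\|f\|_2\|g\|_2.\tag{2}$$
*Every subset of $k^2$ of size at least $C_dq^{2-1/6}$ contains three distinct points $(x_1,x_2)$, $(x_1+P(y),x_2)$, $(x_1,x_2+Q(y))$. Every subset of $k$ of size at least $C_dq^{5/6}$ contains three distinct points $x,x+P(y),x+Q(y)$.*

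The exponent $1/4$ is optimal over general finite fields, for every pair $P,Q$. Indeed, suppose $P,Q$ are defined over $\mathbb F_r$, and take $q=r^2$ and $f=g=1_{\mathbb F_r}$. The left side of (2) is then $\gtrsim r^{-3/2}$, while $\|f\|_2\|g\|_2=r^{-1}$.

For the single pair $(y,y^2)$, estimate (2) is Lewko's, and we do not improve it. The true exponent for $\mathcal N_p$ lies in $[1/4,\,1/2-c]$ and remains unknown.

### 1.3 Operator norms have integer weights

Kavrut and Wu suggested reaching the exponent $1/4$ by iterating Cauchy–Schwarz indefinitely. They noted that this requires square-root cancellation in sums with more and more variables; Lewko met the same obstacle. The next theorem removes the need to estimate these sums individually.

Let $k_n=\mathbb F_{q^n}$ and $\psi_n=\psi\circ\mathrm{Tr}_{k_n/k}$. An *algebraic kernel of complexity at most $c$* is a sequence of matrices $K_n:k_n^a\times k_n^b\to\mathbb C$ of the form
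$$K_n(x,y)=\sum_{i=1}^m\epsilon_i\,q^{nr_i}\sum_{z\in k_n^{s_i}}\psi_n\big(F_i(x,y,z)\big).\tag{3}$$
Here $\epsilon_i=\pm1$, $r_i\in\mathbb Z$, $F_i\in k[x,y,z]$, and $a,b,m,s_i,\deg F_i\le c$.

This class is closed under sums, adjoints, matrix products and multiplication by $q^{nr}$, with controlled complexity. We may also impose polynomial equations and inequations and use rational phases, since
$$1_{G=0}=q^{-n}\sum_u\psi_n(uG),\qquad 1_{G\ne0}=\#\{w:wG=1\}.$$

**Theorem C.** *Let $K$ be an algebraic kernel of complexity at most $c$, not identically zero. There is an integer $w$ such that*
$$1\le\limsup_{n\to\infty}\frac{\|K_n\|}{q^{nw/2}}\le\sup_{n\ge1}\frac{\|K_n\|}{q^{nw/2}}\le C(c).$$
*Consequently, for every integer $v$,*
$$\|K_n\|=o(q^{nv/2})\ \text{ as }n\to\infty\quad\Longrightarrow\quad\|K_1\|\le C(c)\,q^{(v-1)/2}.\tag{4}$$

The hypothesis of (4) requires no rate and no uniformity in $k$. The conclusion is uniform in $k$, and in particular applies to prime fields.

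### 1.4 Two further consequences

Tao's algebraic regularity lemma [Ta, Lemma 5] concerns sets $V$, $W$ and $E\subset V\times W$ that are definable over $k$ by formulas of bounded length, with $p$ large. It partitions $V$ and $W$ into definable sets $V_i,W_j$ of bounded complexity, with $|V_i|\gtrsim|V|$ and $|W_j|\gtrsim|W|$, such that
$$\big||E\cap(A\times B)|-d_{ij}|A||B|\big|\lesssim q^{-1/4}|V_i||W_j|\qquad(A\subset V_i,\ B\subset W_j).\tag{5}$$
Here $d_{ij}$ is the density of $E$ in $V_i\times W_j$. Tao [Ta, Example 7] raised the possibility that $1/4$ can always be replaced by $1/2$, the exponent for the Paley graph.

**Theorem D.** *For the same partitions, (5) holds with $q^{-1/2}$ in place of $q^{-1/4}$.*

Call $P\in k[x,y]$ *special* if it equals $H(F(x)+G(y))$ or $H(F(x)G(y))$ for polynomials $F,G,H$ over $\bar k$. For non-special $P$ in large characteristic, Tao [Ta, Theorem 1] proved that $|P(A,B)|\gtrsim q$ when $|A||B|\ge Cq^{15/8}$.

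**Theorem E.** *Let $P\in k[x,y]$ be non-special of degree at most $d$, and let $p\ge p_0(d)$. For all $A,B\subset k$ with $|A|,|B|\ge C_d$,*
$$|P(A,B)|\gtrsim_d\min\big(q,\ q^{-1/2}|A||B|\big).$$

Thus $15/8$ becomes $3/2$, and expansion begins as soon as $|A|=|B|$ exceeds a large multiple of $\sqrt q$. The sets $A=B=\mathbb F_{\sqrt q}$ show that this starting point and the factor $q^{-1/2}$ are optimal. In prime fields, incidence theorems such as [QH] offer another route to expansion, and they reach smaller sets.

## 2. Proof of Theorem C

A *power sum* is a sequence $S(n)=\sum_\alpha m_\alpha\alpha^n$, with finitely many distinct $\alpha\in\mathbb C^\times$ and nonzero integers $m_\alpha$. Its *length* is $\sum|m_\alpha|$. If $S$ is not identically zero and $\rho=\max|\alpha|$, then
$$|S(n)|\le \operatorname{length}(S)\,\rho^n,\qquad \limsup_n|S(n)|\rho^{-n}\ge1.\tag{6}$$
The second inequality holds because the Cesàro mean of $|S(n)|^2\rho^{-2n}$ is $\sum_{|\alpha|=\rho}m_\alpha^2$.

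We use the following standard results. Fix a prime $\ell\ne p$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.

**(B)** (Bombieri [Bo]; see also [Ka].) If $F\in k[z_1,\dots,z_s]$ has degree at most $c$, then $n\mapsto\sum_{z\in k_n^s}\psi_n(F(z))$ is a power sum of length at most $C_0(c)^{s+1}$.

**(W)** (Deligne [De, 3.3.1 and 3.4.1].) The functor $R^i\pi_!$ takes sheaves that are mixed of integer weights $\le w$ to sheaves that are mixed of integer weights $\le w+i$. The irreducible constituents of a lisse mixed sheaf on a smooth connected variety are pure.

**Lemma 1.** *If $K$ is an algebraic kernel, not identically zero, then*
$$\limsup_n\Big(\sum_{x,y}|K_n(x,y)|^2\Big)^{1/n}$$
*is an integer power of $q$.*

*Proof.* Constants in this proof may depend on $K$ and $k$. By (3), the Grothendieck trace formula and (W), $K$ is the trace function of an integer combination of mixed sheaves of integer weights on $\mathbb A^{a+b}$.

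Stratify $\mathbb A^{a+b}$ into finitely many smooth connected varieties on which these sheaves are lisse. The summands are nonnegative, so the limsup is the maximum of the limsups for the strata. It therefore suffices to treat one stratum $U$ on which $K$ is not identically zero. Let $D=\dim U$.

Let $k_f$ be the field of constants of $U$. Then $U(k_n)$ is empty unless $f\mid n$. When $f\mid n$, our sum is $f$ times the corresponding sum for $U$ regarded as a variety over $k_f$. The answer $q^{w+D}$ found below is unaffected by this change, so we may assume that $U$ is geometrically connected.

On $U$, write our class as $\sum m_i[\mathcal F_i]$. Here the $m_i$ are nonzero integers, and the $\mathcal F_i$ are pairwise non-isomorphic irreducible lisse sheaves, pure of integer weights $w_i$. Put $w=\max w_i$.

If $w_j=w$, the complex conjugate of the trace function of $\mathcal F_j$ is $q^{nw}$ times that of $\mathcal F_j^\vee$. Terms of lower weight are $O(q^{n(w-1)/2})$ pointwise. The trace formula and (W) therefore give
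$$q^{-n(w+D)}\sum_{U(k_n)}|K_n|^2=\sum_{w_i=w_j=w}m_im_j\operatorname{tr}(\mathrm{Fr}^n\mid V_{ij})+O(q^{-n/2}),\tag{7}$$
where $V_{ij}=H_c^{2D}(U_{\bar k},\mathcal F_i\otimes\mathcal F_j^\vee)(D)$ is the space of geometric coinvariants of $\mathcal F_i\otimes\mathcal F_j^\vee$.

The Frobenius eigenvalues on $V_{ij}$ have modulus one. A tensor product of semisimple representations in characteristic zero is semisimple, so Frobenius acts semisimply on $V_{ij}$. The multiplicity of the eigenvalue $1$ is thus the dimension of the $\pi_1(U)$-coinvariants, which is $\delta_{ij}$ by Schur's lemma.

Hence (7) is bounded and has Cesàro mean $\sum_{w_i=w}m_i^2>0$. The limsup for $U$ is $q^{w+D}$. ∎

*Proof of Theorem C.* For $j\ge1$, put
$$S_j(n)=\operatorname{tr}\,(K_nK_n^*)^j.$$
Expanding with (3) gives at most $c^{2j}$ sums of the type in (B), each multiplied by some $\pm q^{nr}$. Each has at most $4cj$ variables and degree at most $c$. Thus $S_j$ is a power sum of length at most $C^{2j}$, where $C=C(c)$.

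Also, $S_j(n)$ is the sum of the squared moduli of the entries of $K_nK_n^*K_n\cdots$, with $j$ factors. This product is an algebraic kernel. By Lemma 1 and (6), there are integers $e_j$ with
$$S_j(n)\le C^{2j}q^{ne_j}\quad(n\ge1),\qquad\limsup_nS_j(n)q^{-ne_j}\ge1.\tag{8}$$

Cauchy–Schwarz on the singular values gives $S_j(n)^2\le S_{j-1}(n)S_{j+1}(n)$ for $j\ge2$. Hence $2e_j\le e_{j-1}+e_{j+1}$, so the integers $e_{j+1}-e_j$ are nondecreasing.

Let $R=\limsup_n\|K_n\|^{1/n}$. Since $\|K_n\|^{2j}\le S_j(n)\le q^{na}\|K_n\|^{2j}$, we have
$$R^{2j}\le q^{e_j}\le q^aR^{2j}.$$
It follows that $0<R<\infty$ and that $e_j$ grows at most linearly. The differences $e_{j+1}-e_j$ therefore equal a fixed integer $w$ for all $j\ge j_0$, and $R^2=q^w$. In particular $e_j\le a+jw$, and (8) gives
$$\|K_n\|^{2j}\le C^{2j}q^{n(a+jw)}.$$
Fix $n$, take $2j$-th roots, and let $j\to\infty$. This yields $\|K_n\|\le Cq^{nw/2}$.

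Finally, let $L=\limsup_n\|K_n\|q^{-nw/2}$. For $j>j_0$ we have $S_j(n)\le\|K_n\|^{2(j-j_0)}S_{j_0}(n)$. By (8), $1\le L^{2(j-j_0)}C^{2j_0}$, and letting $j\to\infty$ gives $L\ge1$. The hypothesis of (4) therefore forces $w\le v-1$. ∎

## 3. Proof of Theorem B

We need only a weak exponential sum estimate.

**Lemma 2.** *Let $W$ be a locally closed subvariety of an affine space over $k$, of dimension at most $D$, where $D\ge1$. Let $\Phi$ be a rational function that is regular on $W$ and nonconstant on each geometric component of dimension $D$. Suppose $p$ is large in terms of the ambient dimension and the degrees defining $W$ and $\Phi$. Then $\sum_{W(k_n)}\psi_n(\Phi)=o(q^{nD})$.*

*Proof.* By (W), it suffices that the Artin–Schreier sheaf of $\Phi$ has $H_c^{2D}=0$. This holds unless $\Phi=h^p-h$ in the function field of some $D$-dimensional geometric component $W_0$.

Suppose that it does. Complete $\Phi$ to a transcendence basis of $\bar k(W_0)$ using coordinate functions. By Bézout's theorem, $\bar k(W_0)$ has bounded degree over the field generated by this basis. But adjoining $h$ to that field gives a subextension of degree $p$, which is impossible for large $p$. ∎

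Let $Y\subset\mathbb A^1$ be the complement of the poles of $P$ and $Q$. Fix $(\alpha,\beta)\in k^2\setminus\{0\}$. On $Y^2$ define
$$\pi=(s,t)=\big(P(y_1)-P(y_2),\,Q(y_1)-Q(y_2)\big),\qquad\phi=\alpha P(y_2)+\beta Q(y_2),$$
and put
$$M_n(s,t)=\sum_{z\in Y(k_n)^2,\ \pi(z)=(s,t)}\psi_n(\phi(z)).$$

**Proposition 3.** $\|M_1\|\lesssim_d q^{1/2}$.

*Proof.* The kernel $M$ has complexity $O_d(1)$. By (4), it suffices to prove that $\|M_n\|=o(q^n)$. Interchanging $P$ and $Q$ if necessary, assume $\alpha\ne0$.

A nonconstant rational function of degree less than $p$ has nonzero derivative. Hence $m=Q'/P'$ is a nonconstant function, of degree at most $4d$. Put
$$\dot m=m'/P',\qquad m_i=m(y_i),\qquad \dot m_i=\dot m(y_i),\qquad\Delta=m_1-m_2.$$
The map $\pi$ is étale on the dense open set $U\subset Y^2$ where $P'(y_1)$, $P'(y_2)$ and $\Delta$ are nonzero. Let $M_n^U$ be the part of $M_n$ coming from $U$.

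*Step 1: $\|M_n-M_n^U\|=o(q^n)$.* The closure $\Gamma$ of $(P,Q)(Y)$ is an irreducible plane curve of degree at most $2d$, and it is not a line. It cannot be invariant under a nonzero translation, since it would then contain $p>2d$ collinear points. By Bézout's theorem, every fibre of $\pi$ over a point other than $(0,0)$ has $O_d(1)$ points.

The set $Y^2\setminus U$ has $O(q^n)$ points over $k_n$. Thus, apart from its $(0,0)$ entry, $M_n-M_n^U$ has Hilbert–Schmidt norm $O(q^{n/2})$.

On each one-dimensional component of $\pi^{-1}(0,0)$, the coordinate $y_2$ is nonconstant, and hence so is $\phi$. Lemma 2 gives $M_n(0,0)=o(q^n)$. Also $M_n^U(0,0)=O(1)$, because $\pi$ is étale on $U$.

*Step 2: $\partial_s\partial_t\phi$ is not identically zero on $U$.* With $u_i=P(y_i)$, we have $ds=du_1-du_2$ and $dt=m_1du_1-m_2du_2$. Hence
$$du_1=\frac{dt-m_2\,ds}{\Delta},\qquad du_2=\frac{dt-m_1\,ds}{\Delta}.$$
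This gives
$$\partial_t\phi=\frac{\alpha+\beta m_2}{\Delta},\qquad \partial_sm_1=-\frac{\dot m_1m_2}{\Delta},\qquad\partial_sm_2=-\frac{\dot m_2m_1}{\Delta},$$
and therefore
$$\partial_s\partial_t\phi=\frac{\dot m_1m_2(\alpha+\beta m_2)-\dot m_2m_1(\alpha+\beta m_1)}{\Delta^3}.$$

If this vanishes identically, then $\dot m/(m(\alpha+\beta m))$ is a constant $\lambda$. The function $\theta=m/(\alpha+\beta m)$ then satisfies
$$d\theta/\theta=\alpha\lambda\,dP.$$
Since $\theta$ is nonconstant of degree at most $4d<p$, the left side has a nonzero residue at each zero of $\theta$ on $\mathbb P^1$. The right side is exact, so all its residues vanish. This is a contradiction.

*Step 3: the fourth moment.* Let $W$ be the variety of quadruples $(z_{ij})_{i,j\in\{1,2\}}\in U^4$ with $\pi(z_{ij})=(s_i,t_j)$ for some $s_1,s_2,t_1,t_2$. Then
$$\|M_n^U\|^4\le\operatorname{tr}\big(M_n^U(M_n^U)^*\big)^2=\sum_{W(k_n)}\psi_n(\Phi),$$
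where $\Phi=\phi(z_{11})-\phi(z_{12})-\phi(z_{21})+\phi(z_{22})$.

The map $(z_{11},s_2,t_2):W\to U\times\mathbb A^2$ is étale. So $s_1,t_1,s_2,t_2$ are étale coordinates on $W$, and $z_{11}$ is dominant on every component. We have
$$\partial_{s_1}\partial_{t_1}\Phi=(\partial_s\partial_t\phi)(z_{11}).$$
By Step 2, $\Phi$ is nonconstant on every component. Lemma 2 gives $\|M_n^U\|^4=o(q^{4n})$. ∎

*Proof of (1) and (2).* We follow the Fourier reduction of [DLS, HLY], keeping the row and column norms as in [LSTW]. Let
$$K(\xi,\eta)=\mathbb E_y\psi(\xi P(y)+\eta Q(y)),\qquad\widetilde K=K-1_{\{(0,0)\}}.$$
Weil's bound gives $|\widetilde K|\lesssim_d q^{-1/2}$ everywhere. With normalized Fourier coefficients, the function inside the norm in (1) is
$$\sum_{u,v\in k^2}\hat f(u)\hat g(v)\widetilde K(u_1,v_2)\,\psi((u+v)\cdot x).$$
Its squared norm is
$$\sum_{h\in k^2}\sum_{\xi,\eta}F_h(\xi)G_h(\eta)L_h(\xi,\eta),\tag{9}$$
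where
$$L_h(\xi,\eta)=\widetilde K(\xi,\eta)\overline{\widetilde K(\xi+h_1,\eta-h_2)},$$
$$F_h(\xi)=\sum_{u:\,u_1=\xi}\hat f(u)\overline{\hat f(u+h)},\qquad G_h(\eta)=\sum_{v:\,v_2=\eta}\hat g(v)\overline{\hat g(v-h)}.$$

The term $h=0$ is $O_d(q^{-1}\|f\|_2^2\|g\|_2^2)$. This is acceptable because $\|f\|_2\le\|f\|_{\rm row}$ and $\|g\|_2\le\|g\|_{\rm col}$.

For $h\ne0$, replacing $\widetilde K$ by $K$ changes only two entries of $L_h$, each by $O_d(q^{-1/2})$. The resulting matrix is
$$q^{-2}\sum_{s,t}\psi(\xi s+\eta t)M_1(s,t),\qquad\text{with }(\alpha,\beta)=(-h_1,h_2).$$
Its norm is $q^{-1}\|M_1\|$. Proposition 3 therefore gives $\|L_h\|\lesssim_d q^{-1/2}$.

Put $f_\xi(x_2)=\mathbb E_{x_1}f(x)\psi(-\xi x_1)$. Then $F_h(\xi)=\mathbb E_{x_2}f_\xi\overline{f_{\xi+h_1}}\,\psi(h_2x_2)$, so Parseval's identity gives
$$\sum_{h,\xi}|F_h(\xi)|^2=\mathbb E_{x_2}\Big(\sum_\xi|f_\xi(x_2)|^2\Big)^2=\|f\|_{\rm row}^4.$$
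Similarly $\sum_{h,\eta}|G_h(\eta)|^2=\|g\|_{\rm col}^4$. By Cauchy–Schwarz, (9) is $O_d(q^{-1/2}\|f\|_{\rm row}^2\|g\|_{\rm col}^2)$. This proves (1). Applying (1) to $f(x_1+x_2)$ and $g(x_1+x_2)$ proves (2). ∎

*Proof of the statements about sets.* Let $A\subset k^2$ have density $\delta\ge C_dq^{-1/6}$, and put $r_i=\mathbb E_i1_A$. Define
$$f=\frac{1_A1_{r_1\ge\delta/4}}{r_1},\qquad g=\frac{1_A1_{r_2\ge\delta/4}}{r_2}.$$
Then $\|f\|_{\rm row},\|g\|_{\rm col}\le2\delta^{-1/2}$, and
$$\mathbb E\big[1_A\,\mathbb E_1f\,\mathbb E_2g\big]=\mathbb E\big[1_A1_{r_1\ge\delta/4}1_{r_2\ge\delta/4}\big]\ge\delta/2.$$
By (1), if $C_d$ is large enough,
$$\mathbb E_x\mathbb E_y1_A(x)f(x_1+P(y),x_2)g(x_1,x_2+Q(y))\ge\frac\delta2-O_d(q^{-1/4}\delta^{-1/2})\ge\frac\delta4.$$

Each value of $y$ contributes at most $16/(q\delta)$. Hence at least $q\delta^2/64$ values of $y$ occur in corners of $A$. Only $O_d(1)$ values are zeros of $P$, $Q$ or $P-Q$, so we can avoid them. For $A\subset k$, apply this argument to $\{(x_1,x_2):x_1+x_2\in A\}$. ∎

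## 4. Proofs of Theorems D and E

In these applications the matrix has a main term. The next lemma removes the main term without identifying it.

**Lemma 4.** *Let $N$ be an algebraic kernel of complexity at most $c$, let $e\in\mathbb Z$, and put $T_n=q^{-ne}N_nN_n^*$. Suppose that*

- *(i) $\operatorname{tr}T_n^2\le B$ for all $n$;*
- *(ii) for each $j\ge3$, the distance from $\operatorname{tr}T_n^j$ to $\mathbb Z$ tends to $0$ as $n\to\infty$.*

*Then there is $g\in\mathbb Q[X]$, depending only on $B$, such that*
$$\|N_1-T_1g(T_1)N_1\|\lesssim_{c,B}q^{(e-1)/2}.$$

*Proof.* There are finitely many monic integer polynomials of degree at most $B$ with all roots in $(0,\sqrt B]$. Let $h$ be their product, so that $h(0)\ne0$.

Let $\lambda_1(n)\ge\lambda_2(n)\ge\cdots$ be the eigenvalues of $T_n$, padded with zeros. By (i), $\lambda_i(n)\le(B/i)^{1/2}$. Every subsequence of the integers $n$ has a further subsequence along which each $\lambda_i(n)$ converges, say to $\lambda_i$. By dominated convergence and (ii), $\sum_i\lambda_i^j\in\mathbb Z$ for all $j\ge3$. Thus
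$$\sum_i\frac{\lambda_i^3}{1-\lambda_iz}$$
is meromorphic on $\mathbb C$ and has integer Taylor coefficients.

By a classical theorem of Borel, such a function is rational. Hence the set $\Lambda$ of distinct nonzero $\lambda_i$ is finite. By Fatou's lemma on rational integer power series, the reduced denominator $\prod_{\lambda\in\Lambda}(1-\lambda z)$ has integer coefficients.

In particular $\prod_\Lambda\lambda\ge1$. The arithmetic–geometric mean inequality gives $|\Lambda|\le\sum_\Lambda\lambda^2\le B$. So $h$ vanishes on $\Lambda$.

Together with the bound $\lambda_i(n)\le(B/i)^{1/2}$, this shows that
$$q^{-ne/2}\|h(T_n)N_n\|=\max_i|h(\lambda_i(n))|\,\lambda_i(n)^{1/2}\longrightarrow0$$
along every such subsequence, and hence along all $n$. Apply (4) to the algebraic kernel $h(T_n)N_n$, and take $g(X)=(1-h(X)/h(0))/X$. ∎

We will check (ii) using the Lang–Weil theorem: if $\dim Z\le D$, then $q^{-nD}|Z(k_n)|$ is within $o(1)$ of an integer.

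### 4.1 Proof of Theorem D

We may assume that $q$ is large. All constants depend only on the complexity. We use three standard facts about definable sets from [CDM] and [Ki]. The last two are the usual statements for pseudofinite fields, transferred to large finite fields by compactness.

- **(D1)** In a definable family, each nonempty fibre has size $\mu q^D+O(q^{D-1/2})$. The pair $(D,\mu)$ lies in a fixed finite subset of $\mathbb Z_{\ge0}\times\mathbb Q_{>0}$ and depends definably on the parameter.
- **(D2)** A definable set of size comparable to $q^D$ lies in a variety of dimension $D$ and bounded complexity.
- **(D3)** A definable set is a Boolean combination of boundedly many sets $\{z:\exists t\ G(z,t)=0\}$, where $t$ is one variable and $G$ has bounded degree.

Let $|V|\asymp q^a$ and $|W|\asymp q^b$, and put $e=a+b$. By (D2), choose varieties $X\supset V$ and $Y\supset W$ of dimensions $a$ and $b$.

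For $G$ as in (D3), let $\nu(z)$ be the number of roots of $G(z,\cdot)$, with $\nu(z)=1$ when this polynomial is zero. Then $\nu$ counts rational points in the fibres of a quasi-finite map. If $\nu\le r$, then
$$r!\,1_{\nu\ge1}=r!-\prod_{i=1}^r(i-\nu).$$
Products of such counting functions count points in fibre products. So, for some bounded integer $J\ge1$, the function $J1_E$ is a bounded integer combination of the fibre counts of quasi-finite maps $Z_i\to X\times Y$ of bounded complexity.

Define $N_n$ by the same combination over $k_n$. This is an algebraic kernel with bounded entries, supported on $X\times Y$. Hence $\operatorname{tr}T_n\lesssim1$, which gives (i). Also $\operatorname{tr}(N_nN_n^*)^j$ is an integer combination of point counts of varieties that are quasi-finite over $X^j\times Y^j$. These have dimension at most $je$, which gives (ii). Thus Lemma 4 applies.

Let $\Pi$ be the orthogonal projection of $\ell^2(V)$ onto the functions constant on each $V_i$. Define $\Pi'$ on $\ell^2(W)$ similarly. We claim that
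$$\|(1-\Pi)T_1\|\lesssim q^{-1/2}.\tag{10}$$

Write $E_v$ for the neighbourhood of $v$. Then
$$T_1(v,v')=J^2q^{-a}\gamma(v,v'),\qquad\gamma(v,v')=q^{-b}|E_v\cap E_{v'}|.$$
By (5) and the counting lemma for paths and four-cycles, $\gamma$ has variance $O(q^{-1/4})$ on each $V_i\times V_{i'}$.

By (D1), $V_i\times V_{i'}$ splits into definable classes on which $\gamma=\mu+O(q^{-1/2})$. The classes are indexed by $\mu\ge0$ in a fixed finite set. The variance bound forces all classes but one to have relative size $O(q^{-1/4})$. By (D1) again, they then have relative size $O(q^{-1})$.

So $\gamma$ differs from a constant on $V_i\times V_{i'}$ by $O(q^{-1/2})$ in normalized $L^2$. This proves (10), even in the Hilbert–Schmidt norm.

Since $\|N_1\|\lesssim q^{e/2}$, Lemma 4 and (10) give $\|(1-\Pi)N_1\|\lesssim q^{(e-1)/2}$. By symmetry the same bound holds for $N_1(1-\Pi')$. Hence
$$\|N_1-\Pi N_1\Pi'\|\lesssim q^{-1/2}(|V||W|)^{1/2}.$$
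Now $N_1=J1_E$, and $\Pi N_1\Pi'$ equals $Jd_{ij}$ on $V_i\times W_j$. Testing against $1_A$ and $1_B$ proves the theorem. ∎

### 4.2 Proof of Theorem E

A polynomial in one variable is special. So for $p>d$, the derivatives $P_x$ and $P_y$ are nonzero. Put
$$R=\frac{P_{xy}}{P_xP_y},\qquad\kappa=R_xP_y-R_yP_x=\partial_x\partial_y\log(P_x/P_y).$$
The following criterion is familiar from the Elekes–Rónyai problem. We include a proof.

**Lemma 5.** *If $p\ge p_0(d)$ and $\kappa\equiv0$, then $P$ is special.*

*Proof.* With $F,G,H$ restricted to degree at most $d$, this is a first-order statement about algebraically closed fields. It therefore suffices to prove it over $\mathbb C$.

The hypothesis gives $P_x/P_y=f(x)/g(y)$ for nonzero rational functions $f,g$. Write $P=H(P_0)$, where $P_0$ is a non-composite polynomial. Then $\mathbb C(P_0)$ is algebraically closed in $\mathbb C(x,y)$.

We have $f\,dx+g\,dy=\lambda\,dP_0$ for some rational function $\lambda$. The left side is closed, so $d\lambda\wedge dP_0=0$. Hence $\lambda=r(P_0)$ for a rational function $r$.

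Suppose $r$ has a pole $z\in\mathbb C$. Then $f\,dx+g\,dy$ has a pole along each component of $\{P_0=z\}$. These components must be lines parallel to the axes, so $P_0=z+F(x)G(y)$.

Otherwise $r$ is a polynomial, and so are $f$ and $g$. If $r$ had a root $z$, then $f(x)$ and $g(y)$ would both vanish on the curve $\{P_0=z\}$, which is impossible. Thus $r$ is constant and $P_0=F(x)+G(y)$. ∎

Now let $P$ be non-special, and let constants depend on $d$. Let $U\subset\mathbb A^2$ be the dense open set where $P_x$, $P_y$ and $\kappa$ are nonzero. The map $(P,R)$ is étale on $U$, so its fibres there have $O(1)$ points.

For $u=(a,a')$ and $v=(b,b')$, define $Z$ by the conditions
$$(a,b),(a',b')\in U,\qquad P(a,b)=P(a',b'),\qquad R(a,b)\ne R(a',b').$$
Let $N_n(u,v)$ be the indicator function of $Z(k_n)$. Each nonempty fibre $Z_u$ is open in the curve
$$\Gamma_u=\{v:P(a,b)=P(a',b')\},$$
which has degree at most $d$. The same holds with $u$ and $v$ interchanged. So $N_n$ has row and column sums $O(q^n)$.

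**Lemma 6.** *For each $u$, there are at most $d^3$ points $\tilde u$ such that $Z_u\cap Z_{\tilde u}$ is infinite over $\bar k$.*

*Proof.* For each such $\tilde u$, there is a component $\gamma$ of $\Gamma_u$ that lies in $\Gamma_{\tilde u}$ and meets $Z_{\tilde u}$. There are at most $d$ choices of $\gamma$. The set $\Sigma=\{\tilde u:\gamma\subset\Gamma_{\tilde u}\}$ is defined by equations of degree at most $d$, so it has at most $d^2$ isolated points. It suffices to show that our $\tilde u$ is isolated in $\Sigma$.

If not, it lies on an irreducible curve $\tilde\gamma\subset\Sigma$. Then $Z\cap(\tilde\gamma\times\gamma)$ is a nonempty open subset of $\tilde\gamma\times\gamma$, so it contains a pair of smooth points. Choose local parameters at these points. Differentiate the identity $P(a,b)=P(a',b')$ in each parameter, and then in both:
$$P_x(a,b)\,\dot a=P_x(a',b')\,\dot a',\qquad P_y(a,b)\,\dot b=P_y(a',b')\,\dot b',$$
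$$P_{xy}(a,b)\,\dot a\dot b=P_{xy}(a',b')\,\dot a'\dot b'.$$
The tangent vectors are nonzero, and $P_xP_y\ne0$ on $U$. Hence $\dot a,\dot a',\dot b,\dot b'$ are all nonzero. Dividing the third equation by the first two gives $R(a,b)=R(a',b')$, contrary to the definition of $Z$. ∎

A finite intersection $Z_u\cap Z_{\tilde u}$ has at most $d^2$ points. By Lemma 6, we can therefore write
$$N_nN_n^*=G_n+H_n,$$
where $G_n$ has entries $O(1)$, and $H_n$ has $O(1)$ nonzero entries in each row and column, each of size $O(q^n)$.

It follows that $\operatorname{tr}(N_nN_n^*)^2\lesssim q^{4n}$, which is (i) with $e=2$. For $j\ge3$, the trace $\operatorname{tr}(N_nN_n^*)^j$ counts the $k_n$-points of a variety. By (i) this count is $O_j(q^{2jn})$, so the variety has dimension at most $2j$. This gives (ii). By Lemma 4,
$$N_1=q^{-2}G_1g(T_1)N_1+q^{-2}H_1g(T_1)N_1+\mathcal E,\qquad\|\mathcal E\|\lesssim q^{1/2}.$$

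The matrix $T_1$ has row and column sums $O(1)$, so $g(T_1)N_1$ has absolute row and column sums $O(q)$. The first term therefore has entries $O(q^{-1})$. The second term has norm $O(1)$, by Schur's test. Hence
$$\sum_{u\in A^2,\ v\in B^2}N_1(u,v)\lesssim q^{-1}|A|^2|B|^2+q^{1/2}|A||B|.\tag{11}$$

Let $S=(A\times B)\cap U$. The complement of $U$ lies in a curve of bounded degree, which contains $O(|A|+|B|)$ points of $A\times B$. Thus $|S|\ge|A||B|/2$ when $C_d$ is large.

There are $O(|S|)$ pairs of points of $S$ at which both $P$ and $R$ agree. So the right side of (11) also bounds the number of all pairs in $S$ at which $P$ agrees. Cauchy–Schwarz gives
$$|P(A,B)|\gtrsim\frac{|A|^2|B|^2}{q^{-1}|A|^2|B|^2+q^{1/2}|A||B|},$$
which proves the theorem. ∎

## 5. Proof of Theorem A

This section is independent of the others. It uses two ideas of Pohoata.

- In a tower of number fields with many small primes, squares occupy an exponentially small proportion of residue classes. Pohoata [Po1] used this to settle the Elekes–Rónyai problem, following the tower constructions in [ABG+] and [BSSZ].
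- A level set of the trace in a totally real field has no nonzero square differences [Po2].

Part 1 transfers the first construction to $\mathbb F_p$, using a tower that depends on $p$. For part 2 we must also prevent reduction modulo $p$ from creating progressions. We do this by showing that very few fields are needed to serve all primes of a given size.

### 5.1 The fields

Let $\rho$ be a large integer. Let $T$ consist of the first $\rho$ primes congruent to $1$ modulo $4$, and let $\Delta$ be their product. Let $S$ be a set of $t=\lfloor\rho^2/5\rfloor$ odd primes outside $T$, and let $M$ be their product. Put $\theta=(2/3)^{t/2}$.

Since $\log\Delta=O(\rho\log\rho)$, we can fix $\rho$ so that
$$\rho+t+2\le\frac{(\rho-1)^2}4,\qquad208\,\theta\Delta\le2^{-\rho-2},\qquad M^2\ge96\Delta.\tag{12}$$

**Lemma 7.** *For each power of two $n$, there is a family $\mathcal K_n$ of at most $2^{\rho n}$ totally real fields of degree $n$ with the following properties.*

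1. *Each field has discriminant at most $\Delta^n$.*
2. *In each field, the primes above $S$ are unramified and have residue degree at most $2$.*
3. *Every prime $p\notin S\cup T$ splits completely in some member of $\mathcal K_n$.*

*Proof.* Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $T$. Its Frattini quotient corresponds to $\mathbb Q(\sqrt r:r\in T)$, so $G$ has generator rank $\rho$. By Shafarevich's bound, its relation rank is at most $\rho+1$ [Ko, Chapter 11].

We cut this tower as in [HMR]. For $p\notin S\cup T$, let $G_p$ be the quotient of $G$ by the relations $\mathrm{Fr}_p=1$ and $\mathrm{Fr}_\ell^2=1$ for $\ell\in S$. Squares lie in the Frattini subgroup, so $G_p$ has generator rank at least $\rho-1$. Its relation rank is at most $\rho+t+2$.

By the Golod–Shafarevich theorem [Ko, Chapter 7], a nontrivial finite $2$-group of generator rank $g$ has relation rank greater than $g^2/4$. By (12), $G_p$ is therefore infinite, and so it has an open subgroup of index $n$. Let $K_p$ be the fixed field of such a subgroup, and let $\mathcal K_n=\{K_p\}$.

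Properties 2 and 3 hold by construction. Property 1 holds because the ramification is tame and confined to $T$.

It remains to count the fields. Each open subgroup of $G$ of index $n$ is reached by a chain of index-two steps. By Schreier's bound, a subgroup of index $m$ has at most $\rho m$ generators, and hence at most $2^{\rho m}$ open subgroups of index two. Thus
$$|\mathcal K_n|\le2^{\rho(1+2+\dots+n/2)}\le2^{\rho n}.\qquad∎$$

### 5.2 A large box with a small quadratic image

Let $N$ be large. Choose the power of two $n$ with $M\le N^{1/(2n)}<M^2$. Then
$$4^n\ge N^{c_0},\qquad c_0=\frac{\log2}{2\log M}.$$
Put $X=4\sqrt\Delta\,N^{1/(2n)}$, so that $M\le X=O(1)$. By (12),
$$(6X^2)^n=(96\Delta)^nN\le N^2.\tag{13}$$

For $K\in\mathcal K_n$ with ring of integers $\mathcal O$, define
$$B_K=\{a\in\mathcal O:|\sigma(a)|\le X\text{ for all }\sigma:K\to\mathbb R\},$$
$$\Omega_K=\{(b-a)^2-M(c-a):a,b,c\in B_K\}.$$

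The lattice $\mathcal O\subset\mathbb R^n$ has covolume at most $\Delta^{n/2}$. By averaging, some translate of $[0,X]^n$ contains at least $X^n\Delta^{-n/2}$ lattice points. Subtracting one of these points from the others gives
$$|B_K|\ge X^n\Delta^{-n/2}=4^n\sqrt N.\tag{14}$$

Every element of $\Omega_K$ is a square modulo $M\mathcal O$, and all its conjugates have absolute value at most $6X^2$. The ring $\mathcal O/M\mathcal O$ is a product of at least $tn/2$ finite fields of odd order. In each of them, at most two thirds of the elements are squares. So at most $\theta^nM^n$ residue classes are squares.

A nonzero algebraic integer has a conjugate of absolute value at least $1$. Distinct elements of one residue class are therefore at distance at least $M$ in the supremum norm on $\mathbb R^n$. Consequently
$$|\Omega_K|\le\theta^nM^n\Big(\frac{12X^2}M+1\Big)^n\le(13\theta X^2)^n=(208\,\theta\Delta)^nN\le2^{-(\rho+2)n}N.\tag{15}$$

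Let $p\in[N,2N]$ be prime. Choose $K\in\mathcal K_n$ in which $p$ splits completely. Let $a\mapsto\bar a\in\mathbb F_p$ be reduction modulo a prime above $p$, and put $\lambda(a)=\bar a/M$.

By (13), a nonzero difference of elements of $B_K$ has absolute norm at most $(2X)^n<N\le p$. Hence $\lambda$ is injective on $B_K$. Moreover,
$$\lambda(a)+(\lambda(b)-\lambda(a))^2-\lambda(c)=M^{-2}\,\overline{(b-a)^2-M(c-a)}.\tag{16}$$

### 5.3 Proof of part 1

Let $A=\lambda(B_K)$ and $C=\{M^{-2}\bar\omega:\omega\in\Omega_K\}$. By (15), $|C|\le p/2$. By (16) with $c=0$, we have $x+y^2\in C$ whenever $x,x+y\in A$. Therefore
$$\mathbb E_x1_A(x)\Big(\mathbb E_y1_A(x+y)1_C(x+y^2)-\mathbb E1_A\,\mathbb E1_C\Big)=\frac{|A|^2}{p^2}\Big(1-\frac{|C|}p\Big)\ge\frac{|A|^2}{2p^2}.$$
The left side is at most $\mathcal N_p\|1_A\|_2^2\|1_C\|_2\le\mathcal N_p|A|/p$. By (14),
$$\mathcal N_p\ge\frac{|A|}{2p}\gtrsim p^{-1/2+c_0}.$$
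This proves part 1 for any $c<c_0$. ∎

### 5.4 Proof of part 2

Call a prime $p\in[N,2N]$ *bad* if it divides the norm of a nonzero element of $\Omega_K$ for some $K\in\mathcal K_n$. By (13), each such norm has at most two prime factors in $[N,2N]$. By Lemma 7 and (15), the number of bad primes is at most
$$2\cdot2^{\rho n}\cdot2^{-(\rho+2)n}N\le2N^{1-c_0}.$$

Suppose $p$ is not bad, and take $K$ and $\lambda$ as above. The traces of elements of $B_K$ are integers in $[-nX,nX]$. Since $nX=O(\log N)$, the trace is constant on some $B'\subset B_K$ with
$$|B'|\gtrsim N^{1/2+c_0}/\log N.$$

Let $A=\lambda(B')$, and suppose that $A$ contains $x,x+y,x+y^2$ with $y\ne0$. Write these elements as $\lambda(a),\lambda(b),\lambda(c)$, where $a,b,c\in B'$ and $a\ne b$. By (16), $p$ divides the norm of
$$\omega=(b-a)^2-M(c-a)\in\Omega_K.$$
Since $K$ is totally real and $\operatorname{Tr}a=\operatorname{Tr}c$,
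$$\operatorname{Tr}\omega=\sum_\sigma\sigma(b-a)^2>0.$$
Thus $\omega\ne0$, so $p$ is bad. This is a contradiction, and $A$ contains no such progression.

Summing the number of bad primes over dyadic intervals proves part 2. Both parts of Theorem A hold with the exponent $c_0/2$. ∎
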